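\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[]{Optimal metrics for long sums of reciprocal eigenvalues on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the metrics of given area that minimize the sum of the reciprocals of the first $m$ Laplace eigenvalues. On the torus, we prove that they are flat for all large $m$. The equilateral torus is then the only minimizer if its $m$-th and $(m+1)$-th eigenvalues coincide, which holds for a set of $m$ of density one, and it is not a minimizer otherwise. On an orientable surface of any positive genus, we prove that minimizers subconverge as $m\to+\infty$ to metrics that minimize the regularized trace of $\Delta^{-1}$. The minimum of this trace over all metrics is attained and decreases strictly with the genus.
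\end{abstract}

\maketitle

The first sharp inequality for the spectrum of a closed surface concerns a sum of reciprocal eigenvalues: Hersch \cite{hersch} proved that the round sphere minimizes $\lambda_1^{-1}+\lambda_2^{-1}+\lambda_3^{-1}$ among spheres of given area. Yang and Yau \cite{yy} bounded the same sum in every genus. On the torus, Berger \cite{berger} conjectured, and Nadirashvili \cite{nad} proved, that the flat equilateral metric minimizes $\lambda_1^{-1}$. Berger also noticed that it does not minimize the sum of the first six reciprocals.

\medskip

There is now a general existence theory for such functionals. Petrides developed a variational method for combinations of eigenvalues in a conformal class \cite{pet22}. He then proved that $\sum_{i=1}^m\lambda_i^{-1}$ has a minimizer among all metrics of given area, for every $m$ and on every closed orientable surface \cite{pet24}. These minimizers correspond to minimal surfaces in ellipsoids, but the theory does not identify them. In positive genus, the sharp results that we know of involve only a few eigenvalues. The most recent ones are due to Wang and Zeng \cite{wz}: three terms in the conformal classes of minimal immersions by first eigenfunctions, and four terms in the class of the Clifford torus. It is asked in \cite{pet24} what the geometry of the minimizers becomes as $m\to+\infty$.

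\medskip

We answer this question. The limiting problem is the minimization of the regularized trace of $\Delta^{-1}$. Morpurgo \cite{morpurgo} solved it on the sphere with the logarithmic Hardy--Littlewood--Sobolev inequality \cite{beckner,cl}. Steiner \cite{steiner} interpreted this trace as a mass, and Okikiolu \cite{ok1,ok2} proved that in positive genus it has a negative minimum in each conformal class. We obtain the following results.
\begin{itemize}
\item In every positive genus, the mass attains its minimum over \emph{all} metrics, and minimizers of long sums subconverge to its minimizers (Theorem \ref{theo:general}).
\item On the torus, the only minimizer of the mass is the equilateral metric (Theorem \ref{theo:mass}).
\item On the torus, the problem is solved exactly for large $m$ (Theorem \ref{theo:torus}). Minimizers are flat, and the equilateral torus is optimal precisely when $m$ is not the last index of one of its eigenvalues. In the remaining cases Berger's phenomenon persists.
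\end{itemize}
The threshold on $m$ comes from a compactness argument and is not explicit. In genus at least two, we do not identify the minimizers of the mass.

\medskip

The sums diverge like $\frac1{4\pi}\log m$, while the geometry is decided by the constant term. Thus no part of the area can be neglected, and errors must be additive. Our main tool is a superadditivity property under splitting of the area measure, which we give in Section \ref{sec1} together with the statements. In Section \ref{sec2} it provides the compactness of minimizing sequences. Degenerations in moduli space are excluded by attaching a handle, following the strategy used for finitely many eigenvalues in \cite{kkms,pet24,kps}. Section \ref{sec3} treats the mass of tori by an isoperimetric comparison inspired by Lin and Lucia \cite{ll}. In Section \ref{sec4} we prove that the flat metric is a local minimizer, uniformly in $m$. There we start from the transplantation method of P\'olya and Schiffer \cite{ps}, and we improve the test space by a flow. The gain is an analogue of the response function of a free Fermi gas.

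\section{The variational approach}\label{sec1}

\subsection{The variational problem and notations}
Surfaces are closed, connected and orientable. Let $0<\bar\lambda_1(g)\le\bar\lambda_2(g)\le\cdots$ be the nonzero Laplace eigenvalues of $g$ multiplied by the area. We set
$$S_m(g)=\sum_{i=1}^m\frac1{\bar\lambda_i(g)},\qquad \sigma_m(\gamma)=\inf_g S_m(g),$$
where the infimum is over all smooth metrics in genus $\gamma$. We write $s_m$ for the value of $S_m$ on the round sphere, so that $s_m=\frac1{4\pi}\log m+c_0+o(1)$ for a constant $c_0$.

The normalized eigenvalues of the flat equilateral torus $g_{eq}$ are the numbers $\frac{8\pi^2}{\sqrt3}(i^2+ij+j^2)$ with $(i,j)\in\mathbb Z^2$.

\begin{theo}\label{theo:torus}
There is $m_0$ such that for $m\ge m_0$, the infimum $\sigma_m(1)$ is attained, and only by flat metrics. Moreover, for $m\ge m_0$:
\begin{enumerate}
\item If $\bar\lambda_m(g_{eq})=\bar\lambda_{m+1}(g_{eq})$, then every metric $g$ on the torus satisfies
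$$\sum_{i=1}^m\frac1{\bar\lambda_i(g)}\ \ge\ \sum_{i=1}^m\frac1{\bar\lambda_i(g_{eq})},$$
with equality only if $g$ is homothetic to $g_{eq}$.
\item Otherwise $g_{eq}$ is not a minimizer, and the minimizers lie at distance $O(m^{-5/8})$ from it in moduli space.
\end{enumerate}
\end{theo}

The multiplicities of the nonzero eigenvalues of $g_{eq}$ are divisible by $6$, so (1) applies whenever $6\nmid m$. It applies to a set of $m$ of density one, because the integers of the form $i^2+ij+j^2$ have density zero.

For a metric $g$ of unit area, let $A_g$ be the area measure and $G_g$ the Green function with zero mean. The Robin function and the mass are
$$R_g(x)=\lim_{y\to x}\Big(G_g(x,y)+\frac1{2\pi}\log d_g(x,y)\Big)+\frac{1+\log\pi}{4\pi},\qquad \M(g)=\int R_g\,dA_g .$$
The constant is chosen so that $R_g=0$ on the round sphere. Then $\M$ is the $\Delta$-mass of \cite{ok2}. Let $\m_\gamma$ be its infimum over all smooth metrics of unit area in genus $\gamma$. Morpurgo's theorem says that $\m_0=0$.

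\begin{theo}\label{theo:general}
Let $\gamma\ge1$. Then $\m_\gamma$ is attained by a smooth metric, $\m_\gamma<\m_{\gamma-1}$, and
$$\sigma_m(\gamma)=s_m+\m_\gamma+o(1)\quad\text{as }m\to+\infty .$$
Let $m_n\to+\infty$ and let $g_n$ be metrics of unit area with $S_{m_n}(g_n)-\sigma_{m_n}(\gamma)\to0$. Then, up to a subsequence and to diffeomorphisms, there is a smooth minimizer $g$ of $\M$ such that the conformal structures of $g_n$ converge smoothly to that of $g$, and $A_{g_n}\rightharpoonup A_g$ weakly.
\end{theo}

\begin{theo}\label{theo:mass}
Every metric $g$ of unit area on the torus satisfies $\M(g)\ge\M(g_{eq})$, with equality only if $g$ is isometric to $g_{eq}$.
\end{theo}

The proofs of Theorems \ref{theo:torus} and \ref{theo:general} allow bounded nonnegative conformal factors. They therefore apply to the minimizers with conical singularities of \cite{pet24}.

\subsection{Extension to measures and superadditivity}
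A \emph{pair} $(X,\mu)$ consists of a Riemann surface and a nonzero measure with bounded nonnegative density. For a signed measure $\xi$ with $L^2$ density and total mass zero, we set
$$\E_X(\xi)=\sup_{f\in H^1(X)}\Big(2\int f\,d\xi-\int|df|^2\Big)=\iint G_g\,d\xi\,d\xi ,$$
where $g$ is any smooth conformal metric of unit area.

Let $L^2_0(\mu)$ be the space of functions with zero $\mu$-mean, and endow $H^1(X)/\R$ with the Dirichlet norm. The natural map $T:H^1(X)/\R\to L^2_0(\mu)$ is compact with dense range. We denote by $\lambda_i^{-1}$ the positive eigenvalues of $T^*T$ and $TT^*$, in decreasing order, and by $S_m(X,\mu)$ the sum of the first $m$ of them. Ky Fan's principle gives
\begin{equation}\label{eq:kyfan}
S_m(X,\mu)=\max_{(f_i)}\sum_{i=1}^m\Var_\mu(f_i)=\max_{(\varphi_i)}\sum_{i=1}^m\E_X(\varphi_i\mu).
\end{equation}
Here $(f_i)$ is orthonormal for the Dirichlet norm, $(\varphi_i)$ is orthonormal in $L^2_0(\mu)$, and $\Var_\mu(f)=\min_c\int(f-c)^2d\mu$.

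The functional $S_m(X,\mu)$ is homogeneous of degree one in $\mu$, and it equals $S_m(g)$ if $\mu=A_g$ has mass one. It is continuous with respect to the $L^2$ norm of the density, since $H^1\subset L^4$. Hence
$$S_m(X,\mu)\ge\mu(X)\,\sigma_m(\gamma)$$
for every pair of genus $\gamma$. With the convention $S_0=\sigma_0=s_0=0$, we set
$$\delta_m=\min_{0\le j\le m}\big(\sigma_j(\gamma)-s_j\big)\le0 .$$
We do not know yet that this nonincreasing sequence is bounded.

\begin{prop}\label{prop:split}
Let $(X,\mu)$ be a pair of mass one. Let $A_1,\dots,A_N$ be a Borel partition of $X$ with $a_j=\mu(A_j)>0$, and let $\mu_j=a_j^{-1}\mu|_{A_j}$. If $m\ge N-1+\sum m_j$, then
\begin{equation}\label{eq:split}
S_m(X,\mu)\ge\sum_j a_jS_{m_j}(X,\mu_j)+\sum_ja_j\E_X(\mu_j-\mu).
\end{equation}
Without the last sum, this holds as soon as $m\ge\sum m_j$. In particular, for $m$ large depending only on $N$,
\begin{equation}\label{eq:split2}
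S_m(X,\mu)\ge s_m+\delta_m-\frac{\log N}{4\pi}-1+\sum_ja_j\E_X(\mu_j-\mu).
\end{equation}
\end{prop}

\begin{proof}
The space $L^2_0(\mu)$ is the orthogonal sum of the spaces $L^2_0(\mu|_{A_j})$ and of the space $V$ of mean-zero functions that are constant on each $A_j$. In the second formula of \eqref{eq:kyfan}, we use an optimal family in each $L_0^2(\mu|_{A_j})$ and an orthonormal basis of $V$, which has dimension $N-1$. The projections on $V$ of the orthonormal functions $a_j^{-1/2}\mathbf 1_{A_j}$ are $a_j^{-1/2}(\mathbf 1_{A_j}-a_j)$. The trace of $\varphi\mapsto\E_X(\varphi\mu)$ on $V$ is therefore the last sum in \eqref{eq:split}. For \eqref{eq:split2}, take $m_j=\lfloor m/N\rfloor-1$.
\end{proof}

Cells of zero mass will always be discarded. We also notice that
\begin{equation}\label{eq:pairs}
\sum_ja_j\E_X(\mu_j-\mu)=\sum_{i<j}a_ia_j\E_X(\mu_i-\mu_j).
\end{equation}

\subsection{The mass as a lower limit}
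Let $g$ be a smooth metric of unit area, with orthonormal eigenfunctions $\phi_i$. Then
\begin{equation}\label{eq:weyl}
\sum_{i=1}^m\frac{\phi_i(x)^2}{\lambda_i}=s_m+R_g(x)+o(1),
\end{equation}
uniformly in $x$ and in $g$ ranging over a $C^\infty$-compact set.

Indeed, the local Weyl law \cite{hormander} states that $\sum_{\lambda_i\le\Lambda}\phi_i(x)^2=\frac\Lambda{4\pi}+O(\sqrt\Lambda)$, with the same uniformity. Summing by parts, the left-hand side of \eqref{eq:weyl} is $\frac1{4\pi}\log m+c_g(x)+O(m^{-1/2})$ for some function $c_g$. If $p_s$ is the heat kernel, then $\sum_i e^{-t\lambda_i}\phi_i(x)^2/\lambda_i=\int_t^\infty(p_s(x,x)-1)\,ds$. Letting $t\to0$ and using the heat parametrix, we see that $c_g-R_g$ is a universal constant. The round sphere determines it.

In particular $S_m(g)-s_m\to\M(g)$, so that
\begin{equation}\label{eq:limsup}
\limsup_{m\to+\infty}\big(\sigma_m(\gamma)-s_m\big)\le\m_\gamma .
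\end{equation}

Let $h$ be a smooth metric of unit area on a surface $Y$, with distance $d$. For a probability measure $\nu$, we set
$$E_h(\nu)=\iint G_h\,d\nu\,d\nu,\qquad I_r(\nu)=\iint\log_+\frac r{d(x,y)}\,d\nu\,d\nu,\qquad \Ent_h(\nu)=\sup_w\int\log w\,d\nu,$$
where $w$ ranges over smooth positive functions with $\int w\,dA_h=1$. It is classical that $\Ent_h(\nu)=\int\rho\log\rho\,dA_h$ if $\nu=\rho A_h$, and that $\Ent_h(\nu)=+\infty$ if $\nu$ has no density. If $E_h(\nu)<+\infty$, we define
$$\M_h(\nu)=\int R_h\,d\nu+\frac1{4\pi}\Ent_h(\nu)-E_h(\nu)\in(-\infty,+\infty].$$
The conformal change formula for the Robin function \cite[Proposition 2.1]{ok2} reads
$$R_{wh}=R_h+\tfrac1{4\pi}\log w-2G_hw+E_h(wA_h).$$
It gives
\begin{equation}\label{eq:conf}
\int R_{wh}\,d\nu-E_{wh}(\nu)=\int R_h\,d\nu+\frac1{4\pi}\int\log w\,d\nu-E_h(\nu),
\end{equation}
and thus $\M(wh)=\M_h(wA_h)$. Smoothing $\nu$ by the heat flow does not increase its entropy, and the other two terms of $\M_h$ converge as the time tends to $0$. Therefore, if $Y$ has genus $\gamma$,
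\begin{equation}\label{eq:relax}
\M_h(\nu)\ge\m_\gamma\quad\text{whenever }E_h(\nu)<+\infty .
\end{equation}

\begin{prop}\label{prop:liminf}
Let $h_n\to h$ smoothly be metrics of unit area on $Y$, and let $Y_n$ be the Riemann surface defined by $h_n$. Let $\nu_n\rightharpoonup\nu$ be probability measures, each $\nu_n$ having a bounded density, such that
\begin{equation}\label{eq:ui}
\lim_{r\to0}\limsup_{n\to+\infty}I_r(\nu_n)=0 .
\end{equation}
Then $E_h(\nu)<+\infty$, and for any $m_n\to+\infty$,
$$\liminf_{n\to+\infty}\big(S_{m_n}(Y_n,\nu_n)-s_{m_n}\big)\ge\M_h(\nu).$$
\end{prop}

\begin{proof}
We have $|G_{h_n}+\frac1{2\pi}\log d|\le C$, and $G_{h_n}\to G_h$ locally uniformly off the diagonal. For each $K$, the functions $\min(G_{h_n},K)$ converge uniformly, and $(G_{h_n}-K)_+\le\frac1{2\pi}\log_+(r/d)$ with $r=Ce^{-2\pi K}$. By \eqref{eq:ui}, we obtain $E_{h_n}(\nu_n)\to E_h(\nu)<+\infty$.

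Fix $w$ as above, and let $g_n$ be the multiple of $wh_n$ of unit area. We test \eqref{eq:kyfan} with the functions $\phi_i/\sqrt{\lambda_i}$ of $g_n$. By \eqref{eq:weyl} and the identity $\sum_{i\ge1}\lambda_i^{-1}(\int\phi_i\,d\nu_n)^2=E_{g_n}(\nu_n)$, we get
$$S_{m_n}(Y_n,\nu_n)\ge s_{m_n}+\int R_{g_n}\,d\nu_n-E_{g_n}(\nu_n)-o(1).$$
We apply \eqref{eq:conf}, let $n\to+\infty$, and take the supremum over $w$.
\end{proof}

\section{Convergence of minimizing sequences}\label{sec2}

For a Riemann surface $X_n$, let $\hat g_n$ be a conformal metric of curvature $1$, $0$ or $-1$, with unit area in the flat case. The main step towards Theorem \ref{theo:general} is the following proposition.

\begin{prop}\label{prop:main}
Let $(X_n,\mu_n)$ be pairs of genus $\gamma\ge0$ and mass one, and let $m_n\to+\infty$. Assume that for some $K$,
\begin{equation}\label{eq:tight}
S_{m_n}(X_n,\mu_n)\le s_{m_n}+\delta_{m_n}+K .
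\end{equation}
Then $(\delta_{m_n})$ is bounded. Up to a subsequence, one of the following holds.
\begin{enumerate}
\item There are diffeomorphisms $\iota_n:Y\to X_n$ such that $\iota_n^*\hat g_n$ converges smoothly and $\iota_n^*\mu_n\rightharpoonup\nu$. If $h$ is a unit-area metric conformal to the limit, then $E_h(\nu)<+\infty$ and $\liminf(S_{m_n}(X_n,\mu_n)-s_{m_n})\ge\M_h(\nu)$.
\item There is $\gamma'\le\max(\gamma-1,0)$ such that $\liminf(S_{m_n}(X_n,\mu_n)-s_{m_n})\ge\m_{\gamma'}$.
\end{enumerate}
\end{prop}

\subsection{Selection of a limit surface}
Let $A,B\subset X_n$ be Borel sets, and let $f$ be a Lipschitz function equal to $1$ on $A$ and to $0$ on $B$. The difference of the normalized restrictions of $\mu_n$ to $A$ and $B$ has energy at least $(\int|df|^2)^{-1}$. We apply \eqref{eq:split2} and \eqref{eq:pairs} to the partition given by $A$, $B$ and the rest. By \eqref{eq:tight}, we obtain for large $n$
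\begin{equation}\label{eq:cap}
\mu_n(A)\mu_n(B)\le C\int_{X_n}|df|^2,
\end{equation}
where $C$ is independent of $n$, $A$, $B$ and $f$.

\begin{cl}\label{cl:limit}
Up to a subsequence, there are a Riemann surface $Y$, a finite set $P\subset Y$, numbers $r_n>0$, and embeddings $\iota_n$ into $X_n$ of open sets exhausting $Z=Y\setminus P$, such that:
\begin{itemize}
\item $r_n^{-2}\iota_n^*\hat g_n$ converges locally smoothly to a conformal metric on $Z$;
\item $\iota_n^*\mu_n$ converges weakly to a probability measure $\nu$ on $Z$ without atoms.
\end{itemize}
If $P=\emptyset$, then the $\iota_n$ are diffeomorphisms and $r_n$ has a positive limit. If $P\neq\emptyset$, then $Y$ has genus $\gamma'\le\max(\gamma-1,0)$.
\end{cl}

\begin{proof}
Let $r_n$ be the least radius of a closed $\hat g_n$-ball of $\mu_n$-mass at least $\frac12$.

Every ball of radius $r$ is covered by $N(\gamma)$ balls of radius $r/8$. This follows by lifting to the universal cover, except for large $r$ in the hyperbolic case. In that case it follows from the thick-thin decomposition: the surface is a union of boundedly many sets of bounded diameter and of boundedly many collars, each of which lies at bounded distance from a segment.

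Thus some ball $\bar B(y_n,r_n/8)$ has mass at least $1/(2N(\gamma))$, while the complement of $B(y_n,r_n/2)$ has mass at least $\frac12$. We apply \eqref{eq:cap} to a piecewise linear function of the distance to $y_n$. This gives
$$A_{\hat g_n}(B(y_n,r_n))\ge c\,r_n^2 .$$
Hence $r_n$ is bounded, and the pointed surfaces $(X_n,r_n^{-2}\hat g_n,y_n)$ have bounded constant curvature and do not collapse. They subconverge smoothly to a complete pointed surface $(Z,y)$.

If $r_n\to0$, then $Z$ is a plane or a flat cylinder. Otherwise, up to scaling, $Z$ is a sphere, a flat torus, or a hyperbolic surface of area at most $4\pi(\gamma-1)$. In all cases $Z$ is conformally $Y\setminus P$. The statement on the genus follows from the Gauss--Bonnet formula.

Let $\nu$ be a vague limit of $\iota_n^*\mu_n$. Points have zero capacity in $Y$, so there are functions $\eta\in C_c^\infty(Z)$, equal to $1$ on $B(y,1)$, with arbitrarily small energy. By \eqref{eq:cap}, the mass outside the support of $\eta$ is small. Thus $\nu(Z)=1$. By the choice of $r_n$, every point satisfies $\nu(\{z\})\le\frac12$. Using a logarithmic cut-off around $z$ in \eqref{eq:cap}, we get $\nu(\{z\})(1-\nu(\{z\}))=0$. Hence $\nu$ has no atom.
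\end{proof}

We fix a smooth conformal metric $h$ of unit area on $Y$, and $\eps\in(0,\frac12)$. Let $L\subset Z$ be compact, with $\nu(\partial L)=0$ and $\nu(L)>1-\eps$. If $P=\emptyset$ we take $L=Y$. We identify $L$ with $\iota_n(L)$. Let $a_n=1-\mu_n(L)$, and let $\nu_n$ and $\nu^\eps$ be the normalized restrictions of $\mu_n$ and $\nu$ to $L$. Then $\nu_n\rightharpoonup\nu^\eps$, and $a_n\le\eps$ for large $n$.

We apply Proposition \ref{prop:split} to $L$ and its complement, with the indices $m_n'=\lfloor(1-\eps)m_n\rfloor$ and $\lfloor\eps m_n\rfloor$. This gives
\begin{equation}\label{eq:cut}
S_{m_n}(X_n,\mu_n)-s_{m_n}\ge(1-a_n)\big(S_{m_n'}(X_n,\nu_n)-s_{m_n'}\big)+a_n\delta_{m_n}-\theta(\eps)-o(1),
\end{equation}
where $4\pi\theta(\eps)=-\log(1-\eps)-\eps\log\eps$. By \eqref{eq:tight}, we deduce
\begin{equation}\label{eq:tight2}
S_{m_n'}(X_n,\nu_n)-s_{m_n'}\le\delta_{m_n}+C\le\delta_{m_n'}+C .
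\end{equation}

\subsection{Transplantation to the limit surface}

\begin{cl}\label{cl:transplant}
There are metrics $h_n\to h$ of unit area on $Y$, defining Riemann surfaces $Y_n$, such that for large $n$
$$S_{m_n'}(X_n,\nu_n)\ge S_{m'_n}(Y_n,\nu_n)-\eps,\qquad \E_{X_n}(\xi)\ge\E_{Y_n}(\xi)-\eps\,|\xi|(L)^2$$
for every $\xi$ of total mass zero supported in $L$.
\end{cl}

\begin{proof}
If $P=\emptyset$, we take $h_n$ conformal to $\iota_n^*\hat g_n$. Otherwise, fix a compact neighborhood $L'\subset Z$ of $L$. Let $\eta\in C_c^\infty(Z)$ be equal to $1$ on $L'$, with small energy. We choose $h_n\to h$ conformal to $\iota_n^*\hat g_n$ near the support of $\eta$.

Let $f=G_{h_n}\xi$. Then
$$\int|d(\eta f)|^2=\int\langle df,d(\eta^2f)\rangle+\int f^2|d\eta|^2=\E_{Y_n}(\xi)+\int f^2|d\eta|^2 .$$
Using $\eta f$ as a test function on $X_n$, we obtain
$$\E_{X_n}(\xi)\ge\E_{Y_n}(\xi)-\int f^2|d\eta|^2 .$$
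For large $n$ we have $|G_{h_n}|\le C_L$ on $(Y\setminus L')\times L$, with $C_L$ independent of $\eta$. Thus $|f|\le C_L|\xi|(L)$ on the support of $d\eta$. If $\xi_i=\varphi_i\nu_n$ for an orthonormal family $(\varphi_i)$, Bessel's inequality also gives $\sum_if_i^2\le C_L^2$ there. It remains to choose $\eta$ with $2C_L^2\int|d\eta|^2\le\eps$.
\end{proof}

\subsection{Non-concentration of the energy}

\begin{cl}\label{cl:ui}
The measures $\nu_n$ satisfy \eqref{eq:ui}.
\end{cl}

\begin{proof}
For small $r$, there are $N_0$ partitions of $Y$, with $N_0$ independent of $r$, having the following properties. Each has at most $Cr^{-2}$ cells, of diameter at most $r$. Any two points at distance less than $r/10$ lie in a common cell of one of the partitions. To construct them, take the balls of radius $r/5$ centered at a maximal $r/10$-separated set, divide them into $N_0$ disjoint families, and complete each family to a partition.

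Consider one of these partitions, with masses $a_j$ and normalized restrictions $\nu_{n,j}$ of $\nu_n$. We have
\begin{align*}
\sum_ja_j\E_{Y_n}(\nu_{n,j}-\nu_n)&=\sum_ja_jE_{h_n}(\nu_{n,j})-E_{h_n}(\nu_n)\\
&\ge\frac1{2\pi}\log\frac1r+\frac1{2\pi}\sum_ja_jI_r(\nu_{n,j})-E_{h_n}(\nu_n)-C .
\end{align*}
We insert this in \eqref{eq:split2} for the pair $(X_n,\nu_n)$, using Claim \ref{cl:transplant} and \eqref{eq:tight2}. The term $\frac1{2\pi}\log\frac1r$ compensates for $\frac1{4\pi}\log N$. For $n\ge n(r)$ we obtain
$$\sum_ja_jI_r(\nu_{n,j})\le C+2\pi E_{h_n}(\nu_n),$$
with $C$ independent of $r$. Let $\omega_n(r)=\max_x\nu_n(\bar B(x,r))$. Then $a_j^2\le\omega_n(r)a_j$, and summing over the partitions gives
\begin{equation}\label{eq:absorb}
I_{r/10}(\nu_n)\le N_0\,\omega_n(r)\big(C+2\pi E_{h_n}(\nu_n)\big).
\end{equation}
Since $\nu^\eps$ has no atom, $\limsup_n\omega_n(r)\to0$ as $r\to0$. Moreover
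$$2\pi E_{h_n}(\nu_n)\le C+\log(10/r)+I_{r/10}(\nu_n).$$
Using \eqref{eq:absorb} for one $r$ such that $N_0\omega_n(r)\le\frac12$ for large $n$, we see that $E_{h_n}(\nu_n)$ is bounded. Then \eqref{eq:absorb} for all small $r$ proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
By Claims \ref{cl:transplant} and \ref{cl:ui} and Proposition \ref{prop:liminf},
$$\liminf_{n\to+\infty}\big(S_{m_n'}(X_n,\nu_n)-s_{m_n'}\big)\ge\M_h(\nu^\eps)-\eps>-\infty .$$
By \eqref{eq:tight2}, the sequence $(\delta_{m_n})$ is bounded. We now use \eqref{eq:cut} and let $\eps\to0$. If $P=\emptyset$, then $\nu^\eps=\nu$ and we obtain (1). Otherwise $\M_h(\nu^\eps)\ge\m_{\gamma'}$ by \eqref{eq:relax}, and we obtain (2).
\end{proof}

\begin{cor}\label{cor:bounded}
For every $\gamma\ge0$, we have $\sigma_m(\gamma)=s_m+O(1)$ and $\m_\gamma>-\infty$.
\end{cor}

\begin{proof}
If $(\delta_m)$ were unbounded, there would be $m_n\to+\infty$ with $\sigma_{m_n}(\gamma)-s_{m_n}=\delta_{m_n}\to-\infty$. Almost minimizers of $S_{m_n}$ would then satisfy \eqref{eq:tight}, contradicting Proposition \ref{prop:main}. We conclude with \eqref{eq:limsup}.
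\end{proof}

Consequently, \eqref{eq:tight} holds whenever $S_{m_n}(X_n,\mu_n)-s_{m_n}$ is bounded from above.

\subsection{Attaching a handle}

\begin{cl}\label{cl:handle}
If $g$ is a smooth metric of unit area on a surface $Y$ of genus $\gamma-1$, then $\m_\gamma<\M(g)$.
\end{cl}

\begin{proof}
Let $z$ and $w$ be holomorphic coordinates on disjoint disks centered at two points $p$ and $q$. We set $D_r=\{|z|<r\}\cup\{|w|<r\}$. For small $\eps$, let $X$ be the Riemann surface of genus $\gamma$ obtained by removing $D_{\eps^2}$ and gluing the two circles by $zw=\eps^4$. Let $\mu$ be the restriction of $A_g$ to $Y\setminus D_\eps$, and let $a=A_g(D_\eps)=O(\eps^2)$.

\medskip
\noindent\textbf{Step 1: comparison of the energies.}
Let $\xi=\varphi\mu$ with $\varphi\in L^2_0(\mu)$, and let $f=G_g\xi$, which is harmonic in $D_\eps$. On $D_{3\eps^2}$ we write $df=-*df'$, where $f'$ has mean zero on each disk. Let $\chi$ be a cut-off function supported in $D_{3\eps^2}$, equal to $1$ on $D_{2\eps^2}$, with $|d\chi|\le C\eps^{-2}$.

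The form $\alpha=df+*d(\chi f')$ vanishes on $D_{2\eps^2}$. It therefore defines a form on $X$ such that $\int\langle\alpha,dF\rangle=\int F\,d\xi$ for every $F\in C^\infty(X)$. Exact and coexact forms on $Y$ are orthogonal, so the Poincar\'e inequality gives
$$\|\alpha\|^2\le\E_Y(\xi)+C\int_{D_{3\eps^2}}|df|^2 .$$

Fix a coclosed form $\alpha'$ on $Y\setminus\{p,q\}$ equal to $d\log|z|$ near $p$ and to $-d\log|w|$ near $q$. It is obtained by adding coexact forms to $2\pi\,du$, where $u=G_g(\cdot,q)-G_g(\cdot,p)$. It descends to a coclosed form on $X$, with $\|\alpha'\|^2\le C|\log\eps|$. Since $*d(\chi f')$ is orthogonal to $d\log|z|$ and $d\log|w|$, we have
$$\langle\alpha,\alpha'\rangle=2\pi(f(q)-f(p))=2\pi\int u\,d\xi .$$
Now $\E_X(\xi)\le\|\alpha+t\alpha'\|^2$ for all $t\in\R$. Minimizing in $t$, we find
$$\E_X(\xi)+\frac c{|\log\eps|}\Big(\int u\,d\xi\Big)^2\le\E_Y(\xi)+C\int_{D_{3\eps^2}}|df|^2 .$$

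We sum this over the first $m$ eigenfunctions $\varphi_i$ of $(X,\mu)$. By Bessel's inequality, $\sum_i|df_i|^2\le C\eps^{-2}$ on $D_{3\eps^2}$. Also $\sum_{i\le m}(\int u\varphi_i\,d\mu)^2\to\Var_\mu(u)\ge c$ as $m\to+\infty$. Thus, for large $m$,
$$S_m(X,\mu)\le S_m(Y,\mu)+C\eps^2-\frac c{|\log\eps|}.$$

\noindent\textbf{Step 2: conclusion.}
Let $j=\lfloor am\rfloor$. Proposition \ref{prop:split} gives $S_{m+j}(g)\ge S_m(Y,\mu)+a\,\sigma_j(\gamma-1)$. By \eqref{eq:weyl} and Corollary \ref{cor:bounded},
$$\limsup_{m\to+\infty}\big(S_m(Y,\mu)-(1-a)s_m\big)\le\M(g)+Ca|\log a| .$$
On the other hand, Proposition \ref{prop:liminf} for a constant sequence and \eqref{eq:relax} give
$$\liminf_{m\to+\infty}\big(S_m(X,\mu)-(1-a)s_m\big)\ge(1-a)\m_\gamma .$$
Hence $\m_\gamma\le\M(g)+C\eps^2|\log\eps|-c/|\log\eps|$, which proves the claim for small $\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:general}}
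We argue by induction on $\gamma$, knowing that the round sphere attains $\m_0$. If $\m_{\gamma-1}$ is attained, Claim \ref{cl:handle} gives $\m_\gamma<\m_{\gamma-1}<\cdots<\m_0$.

Let $(X_n,\mu_n)$ be pairs of mass one with $S_{m_n}(X_n,\mu_n)-\sigma_{m_n}(\gamma)\to0$. By \eqref{eq:limsup}, Proposition \ref{prop:main} applies and its second case is impossible. With \eqref{eq:relax}, we obtain $\M_h(\nu)=\m_\gamma$. Since $(m_n)$ is arbitrary, we also obtain $\sigma_m(\gamma)-s_m\to\m_\gamma$.

It remains to prove that $\nu$ has a smooth positive density. Its entropy is finite, so $\nu=\rho A_h$ with $\rho\log\rho\in L^1$. The function $u=G_h\rho$ is then bounded, because $\rho\log(1/d)\le\rho\log\rho+1/d$. By convexity of $E_h$, any probability measure $\nu'$ of finite energy satisfies
$$\M_h(\nu')\le\int(R_h-2u)\,d\nu'+\frac1{4\pi}\Ent_h(\nu')+E_h(\nu),$$
with equality for $\nu'=\nu$. The right-hand side has a unique minimizer, whose density is proportional to $e^{8\pi u-4\pi R_h}$. Since $\nu$ minimizes $\M_h$, it is this minimizer. As $\Delta_hu=\rho-1$, elliptic regularity shows that $\rho$ is smooth and positive. The metric $g=\rho h$ has the required properties. \qed

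\section{The minimal mass on tori}\label{sec3}

We prove Theorem \ref{theo:mass}. Let $h$ be the flat metric of unit area whose modulus $\tau$ lies in the standard fundamental domain. We set $b=\operatorname{Im}\tau$ and $q=e^{2\pi i\tau}$. The Robin function of $h$ is a constant $R(\tau)$. By Kronecker's limit formula, with $\eta$ the Dedekind function,
\begin{equation}\label{eq:kronecker}
4\pi R(\tau)=1-\log\big(4\pi b|\eta(\tau)|^4\big)=1-\log(4\pi b)+\frac{\pi b}3-4\log\prod_{n\ge1}|1-q^n| .
\end{equation}
The function $b|\eta|^4$ attains its maximum only at the equilateral modulus $\tau_{eq}$ \cite{ops}. There $q<0$ and the product is larger than $1$, so that
\begin{equation}\label{eq:req}
4\pi R(\tau_{eq})<1-\log(2\sqrt3\,\pi)+\frac\pi{2\sqrt3}<-0.48 .
\end{equation}

A smooth domain of area $a$ has perimeter at least $I(a)$, where
$$I(a)^2=\min\{4\pi a,\ 4\pi(1-a),\ 4/b\}.$$
Indeed, either its boundary has at least two noncontractible components, each of length at least $b^{-1/2}$, or the domain or its complement lifts to the plane.

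Let $g=\rho h$ have unit area. Let $\rho^*$ be the decreasing rearrangement of $\rho$ on $[0,1]$, and let $M(a)=\int_0^a(\rho^*-1)$, so that $0\le M(a)\le1-a$. For any smooth $u$, the Hardy--Littlewood and P\'olya--Szeg\H o inequalities give
$$2\int u(\rho-1)\,dA_h-\int|du|^2\le\int_0^1\big(2|u^{*\prime}|M-I^2|u^{*\prime}|^2\big)\,da\le\int_0^1\frac{M^2}{I^2}\,da .$$
Thus $E_h(\rho A_h)\le\int_0^1M^2/I^2$.

We also view $\rho^*$ as an axisymmetric density on the round sphere of unit area. Its energy there is $\int_0^1M^2/(4\pi a(1-a))$. Since $\m_0=0$, this is at most $\frac1{4\pi}\int\rho\log\rho\,dA_h$. Therefore
\begin{equation}\label{eq:talenti}
\M(g)\ge R(\tau)+\int_0^1M(a)^2\Big(\frac1{4\pi a(1-a)}-\frac1{I(a)^2}\Big)da .
\end{equation}

If $b\le4/\pi$, the weight in \eqref{eq:talenti} is positive almost everywhere. Then $\M(g)\ge R(\tau)\ge R(\tau_{eq})$, with equality only if $\rho=1$ and $\tau=\tau_{eq}$.

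Assume now that $\beta=\pi b/4>1$, and set $y=\sqrt{1-1/\beta}$. We use $M\le1-a$ and the change of variable $a=(1-x)/2$:
\begin{align*}
4\pi\big(R(\tau)-\M(g)\big)&\le\int_0^1(1-a)^2\Big(4\beta-\frac1{a(1-a)}\Big)_+da\\
&=\int_0^y(1+x^2)\Big(\beta-\frac1{1-x^2}\Big)dx=:J(\beta).
\end{align*}
Since $|q|\le e^{-8}$, formula \eqref{eq:kronecker} gives $4\pi\M(g)\ge F(\beta)-0.002$, where
$$F(\beta)=1-\log(16\beta)+\frac{4\beta}3-J(\beta).$$
We compute
$$F'(\beta)=\frac43-(1-y^2)-y-\frac{y^3}3=\frac{(1-y)^3}3\ge0 .$$
Hence $4\pi\M(g)\ge\frac73-\log16-0.002>-0.45$. By \eqref{eq:req}, $\M(g)>\M(g_{eq})$. \qed

\section{Minimizers on tori for large $m$}\label{sec4}

We write $\sigma_m=\sigma_m(1)$. A Riemann surface of genus one is written $X=\R^2/\Gamma$, with Lebesgue measure $dx$ of mass one. Most of this section is devoted to the following proposition.

\begin{prop}\label{prop:flat}
For $m$ large enough, every pair $(X,\mu)$ of genus one and mass one with $S_m(X,\mu)\le\sigma_m+1/m$ satisfies
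$$S_m(X,\mu)\ge S_m(X,dx),$$
with equality only if $\mu=dx$.
\end{prop}

It is enough to consider a sequence of such pairs with $m\to+\infty$. We omit the index and write $\mu=\rho\,dx$. By Theorems \ref{theo:general} and \ref{theo:mass}, we may assume that $\Gamma$ converges to the equilateral lattice and that $\mu-dx\rightharpoonup0$. The constants $c,C>0$ are independent of $m$.

\subsection{A density bound down to the wavelength}

\begin{cl}\label{cl:density}
We have $\lambda_m(X,\mu)\ge cm$, and $\mu(B(x,r))\le Cr^2$ for all $x$ and all $r\ge m^{-1/2}$.
\end{cl}

\begin{proof}
If a pair of mass one satisfies $S_j\le\sigma_j+1$, then Corollary \ref{cor:bounded} gives
$$\frac{j}{2\lambda_j}\le S_j-S_{\lfloor j/2\rfloor}\le\sigma_j+1-\sigma_{\lfloor j/2\rfloor}\le C .$$
This proves the first assertion. Testing $S_{j+1}$ on almost minimizers of $S_j$, we also obtain $\sigma_{j+1}\le\sigma_j+C/j$.

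Fix $r_0$ smaller than the injectivity radius, such that all balls of radius $r_0$ have mass at most $\frac14$. Let $r\le r_0$ and $A=B(x,r)$, and assume that $a=\mu(A)\ge1/m$. We apply \eqref{eq:split} to $A$ and its complement, with the indices $m''=\lceil am\rceil$ and $m'=m-1-m''$. We have
$$\sigma_{m'}\ge\sigma_m-Ca,\qquad\sigma_{m''}\ge\sigma_m+\frac1{4\pi}\log a-C .$$
Since $S_m(X,\mu)\le\sigma_m+a$, we obtain
$$\E_X\big(a^{-1}\mu|_A-\mu\big)\le\frac1{4\pi}\log\frac1a+C .$$
We bound the left-hand side from below with the test function $\frac1{2\pi}\log_+\big(r_0/\max(r,d(x,\cdot))\big)$. This gives
$$\log\frac{\mu(B(x,r))}{r^2}\le C+4\int_r^{r_0}\mu(B(x,s))\,\frac{ds}s\qquad\text{if }\mu(B(x,r))\ge\frac1m .$$
Using $\mu(B(x,s))\le\frac14$ in the integral, we get $\mu(B(x,r))\le Cr+1/m$ for all $r\le r_0$. With this bound, the integral is at most $C$ for $r\ge m^{-1/2}$, and the claim follows.
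\end{proof}

\subsection{Comparison with the flat metric}
We work in the complex space $L^2(X,dx)$, with the basis $e_p=e^{ip\cdot x}$. Here $p$ ranges over the dual lattice, which has covolume $4\pi^2$. Let $B$ consist of $0$ and of $m$ shortest nonzero vectors. Let $k=\max_B|p|$, so that $k^2\sim4\pi m$, and let $\Pi_0$ be the orthogonal projection on the span of $(e_p)_{p\in B}$. Let $D$ be the multiplier with $De_p=|p|^{-1}e_p$ for $p\ne0$ and $De_0=0$.

By \eqref{eq:kyfan}, the numbers $\lambda_i(X,\mu)^{-1}$ are the positive eigenvalues of
$$\mathbf A=D\rho D-\langle\cdot,v\rangle v,\qquad v=D(\rho).$$
We fix $t=\lambda_m(X,\mu)^{-1}$. Then $t\le Ck^{-2}$ by Claim \ref{cl:density}, and $\tr(\mathbf A-t)_+=S_m(X,\mu)-mt$.

Let $\mathcal C$ be the set of operators $0\le\Pi\le1$ such that $\Pi e_0=e_0$ and $\Pi e_p=0$ for $|p|>5k/2$. For a density $\rho'$ we set
$$\Phi(\rho')=\max_{\Pi\in\mathcal C}\tr\big((D\rho'D-t)(\Pi-\Pi_0)\big)\ge0 .$$
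We test $\mathbf A-t$ with $\Pi-\langle\cdot,e_0\rangle e_0$. Since $\tr(D\rho D\,\Pi_0)=S_m(X,dx)$, we obtain
\begin{equation}\label{eq:gainloss}
S_m(X,\mu)-S_m(X,dx)\ge\Phi(\rho)-\sum_{0<|q|\le5k/2}\frac{|\hat\rho(q)|^2}{|q|^2}.
\end{equation}
We will show that the gain $\Phi(\rho)$ dominates the last sum. The functional $\Phi$ is convex and invariant under translations. Thus $\Phi(\rho)\ge\Phi(\rho_\ell)$, where $\rho_\ell$ is the heat regularization defined by $\hat\rho_\ell(q)=e^{-|q|^2/\ell^2}\hat\rho(q)$.

We now construct test operators. Let $\psi$ be a real trigonometric polynomial of mean zero, and let $w$ be the gradient field with divergence $\psi$. The operator $\Omega=w\cdot\nabla+\frac12\psi$ is skew-adjoint, and
\begin{equation}\label{eq:entries}
\langle\Omega e_p,e_{p+q}\rangle=\hat\psi(q)\,\frac{|p+q|^2-|p|^2}{2|q|^2}.
\end{equation}
The unitary group $U_s=e^{s\Omega}$ is the composition with the flow of $w$, multiplied by the square root of the Jacobian. In particular $\|U_se_p\|_\infty\le e^{\|\psi\|_\infty}$ for $0\le s\le1$.

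Let $\zeta$ be the multiplier $\zeta_0(|p|/k)$, where $0\le\zeta_0\le1$ is smooth, supported in $[\frac14,\frac52]$, and equal to $1$ on $[\frac12,2]$. Then
$$\Pi_0+\zeta(U_s\Pi_0U_s^*-\Pi_0)\zeta=\zeta U_s\Pi_0U_s^*\zeta+(1-\zeta^2)\Pi_0\in\mathcal C .$$
We set $D'=\zeta D$, with symbol $D'(p)$, and $H=D'\rho_\ell D'-t\zeta^2$. Then
$$\Phi(\rho)\ge F(1),\qquad F(s)=\tr\big(H(U_s\Pi_0U_s^*-\Pi_0)\big).$$
We have $F(0)=0$ and
\begin{equation}\label{eq:derivatives}
\begin{split}
F''(s)&=\tr\big(U_s^*[H,\Omega]U_s\,[\Omega,\Pi_0]\big),\\
F'''(s)&=\tr\big(U_s^*[[H,\Omega],\Omega]U_s\,[\Omega,\Pi_0]\big).
\end{split}
\end{equation}
Let $B_q=\{p\in B:\ p+q\notin B\}$. By \eqref{eq:entries},
\begin{equation}\label{eq:first}
\begin{split}
F'(0)&=\sum_{q\ne0}b(q)\operatorname{Re}\big(\overline{\hat\rho_\ell(q)}\,\hat\psi(q)\big),\\
b(q)&=\sum_{p\in B_q}\frac{|p+q|^2-|p|^2}{|q|^2}\,D'(p)D'(p+q).
\end{split}
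\end{equation}
Every term of $b(q)$ is nonnegative. We also set, for $|q|\le k/2$,
$$a(q)=\sum_{p\in B_q}\frac{(|p+q|^2-|p|^2)^2}{4|q|^4}\Big(\frac1{|p|^2}-\frac1{|p+q|^2}\Big).$$

\begin{cl}\label{cl:count}
For large $m$, we have $b(q)\ge c$ for all $0<|q|\le11k/4$. For bounded $q\neq0$, as $m\to+\infty$,
$$b(q)\to\frac1{4\pi},\qquad a(q)\to\frac3{16\pi}.$$
\end{cl}

\begin{proof}
Write $q=nq_0$ with $q_0$ primitive and $n\ge1$. The lattice lines parallel to $q$ are $4\pi^2/|q_0|$ apart. On each of them, $B$ is an interval of consecutive points. If this interval has at least $n$ points, then exactly $n$ of them belong to $B_q$. These lie within distance $|q|$ of the front end of the chord cut out by the disk of radius $k$.

If $|q|\le k/10$, the lines at distance at most $k/2$ from the origin provide $ck|q|$ points of $B_q$ with $p\cdot q\ge k|q|/2$. Each of them contributes at least $c/(k|q|)$ to $b(q)$.

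If $k/10\le|q|\le11k/4$, the open set $\{k/2<|p|<k<|p+q|<2k\}$ is not empty. By compactness in $|q|/k$, it contains a disk of radius $ck$ on which $|p+q|^2-|p|^2\ge ck^2$. This gives $ck^2$ terms of size at least $ck^{-2}$.

For bounded $q$, we label the lines by their signed distance $k\sin\theta$ to the origin. The sums defining $b(q)$ and $a(q)$ are then Riemann sums for the measure $\frac{k|q|}{4\pi^2}\cos\theta\,d\theta$ on $(-\frac\pi2,\frac\pi2)$, and $|p+q|^2-|p|^2=2k|q|\cos\theta+o(k)$. Their limits are $\frac1{2\pi^2}\int\cos^2\theta\,d\theta=\frac1{4\pi}$ and $\frac1{2\pi^2}\int\cos^4\theta\,d\theta=\frac3{16\pi}$.
\end{proof}

\subsection{Low frequencies}

\begin{cl}\label{cl:low}
For each fixed $Q\ge1$ and for $m$ large,
$$\Phi(\rho)\ge\frac{0.98}{12\pi}\sum_{0<|q|\le Q}|\hat\rho(q)|^2 .$$
\end{cl}

\begin{proof}
We take $\ell=20Q$ and $\psi=\frac23\sum_{0<|q|\le Q}\hat\rho_\ell(q)e_q$. Since $\mu-dx\rightharpoonup0$, both $\|\psi\|_2$ and $\|\rho_\ell-1\|_{C^1}$ tend to $0$. In this proof, constants may depend on $Q$.

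We write $H=H_0+H_1$, with $H_0=D'^2-t\zeta^2$ and $H_1=D'(\rho_\ell-1)D'$, and accordingly $F=F_0+F_1$. The operator $[\Omega,\Pi_0]$ only involves frequencies at bounded distance from the circle of radius $k$. It has rank $O(k)$ and norm $O(k\|\psi\|_2)$. Hence its trace norm is $O(k^2\|\psi\|_2)$.

The symbols of $kD'$ and $k^2H_0$ are functions of $p/k$ with bounded support and bounded derivatives. A commutator with $\Omega$ takes a finite difference of the symbol, which compensates for the factor $O(k)$ in \eqref{eq:entries}. Using also $[\rho_\ell,\Omega]=-w\cdot\nabla\rho_\ell$, we obtain the operator norm bounds
$$\|[[H_0,\Omega],\Omega]\|\le Ck^{-2}\|\psi\|_2^2,\qquad\|[H_1,\Omega]\|\le Ck^{-2}\|\rho_\ell-1\|_{C^1}\|\psi\|_2 .$$
By \eqref{eq:derivatives}, both $F_0'''$ and $F_1''$ are $o(\|\psi\|_2^2)$, uniformly on $[0,1]$.

Since $H_0$ is diagonal, we have $F_0'(0)=0$ and
$$\tfrac12F_0''(0)=-\sum_q\sum_{p\in B_q}|\langle\Omega e_p,e_{p+q}\rangle|^2\big(H_0(p)-H_0(p+q)\big)=-\sum_qa(q)|\hat\psi(q)|^2 .$$
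Taylor's formula, \eqref{eq:first} and Claim \ref{cl:count} give
$$F(1)=\Big(\frac23\cdot\frac1{4\pi}-\frac49\cdot\frac3{16\pi}+o(1)\Big)\sum_{0<|q|\le Q}|\hat\rho_\ell(q)|^2 .$$
The coefficient is $\frac1{12\pi}+o(1)$, and $e^{-2Q^2/\ell^2}>0.99$.
\end{proof}

\subsection{High frequencies}

\begin{cl}\label{cl:high}
For $m$ large and all $1\le\ell\le5k/2$,
$$\sum_{\ell/2\le|q|\le\ell}|\hat\rho(q)|^2\le C\,\Phi(\rho).$$
\end{cl}

\begin{proof}
Let $0\le\varphi\le1$ be smooth, supported in $[\frac13,\frac{11}{10}]$, and equal to $1$ on $[\frac12,1]$. For $\eps\in(0,1)$, we take
$$\psi=\eps\sum_q\varphi(|q|/\ell)\hat\rho(q)e_q,\qquad\text{and we set}\qquad N=\sum_q\varphi(|q|/\ell)|\hat\rho(q)|^2 .$$
Then $\|\psi\|_2^2\le\eps^2N$, and $F'(0)\ge c\eps N$ by Claim \ref{cl:count}. It suffices to prove that
\begin{equation}\label{eq:second}
|F''(s)|\le C\|\psi\|_2^2\qquad\text{for }0\le s\le1,
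\end{equation}
since a fixed small $\eps$ then gives $F(1)\ge cN$.

The functions $\rho_\ell$ and $\psi$ are convolutions of $\mu$ with Schwartz kernels at the scale $1/\ell\ge cm^{-1/2}$. Claim \ref{cl:density} therefore gives
$$\|\rho_\ell\|_\infty+\|\psi\|_\infty\le C,\qquad\|\nabla\rho_\ell\|_\infty\le C\ell .$$
Moreover $\|\nabla w\|_2=\|\psi\|_2$ and $\|w\|_2\le C\|\psi\|_2/\ell$.

Let $K$ be one of the operators $kD'$ and $\zeta^2$. It is the convolution on $\R^2$ with $k^2\kappa(ky)$, for a fixed Schwartz function $\kappa$. Thus $K$ is uniformly bounded on $L^2$ and on $L^\infty$. An integration by parts gives
\begin{align*}
[K,\Omega]u(x)=\int_{\R^2}\Big(&k^3\nabla\kappa(ky)\cdot\big(w(x-y)-w(x)\big)\\
&-\tfrac12k^2\kappa(ky)\big(\psi(x-y)+\psi(x)\big)\Big)u(x-y)\,dy .
\end{align*}
Since $\|w(\cdot-y)-w\|_2\le|y|\,\|\nabla w\|_2$, we get $\|[K,\Omega]u\|_2\le C\|\psi\|_2\|u\|_\infty$. Now
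$$[H,\Omega]=[D',\Omega]\rho_\ell D'+D'\rho_\ell[D',\Omega]-D'(w\cdot\nabla\rho_\ell)D'-t[\zeta^2,\Omega].$$
It follows that $\|[H,\Omega]u\|_2\le Ck^{-2}\|\psi\|_2\|u\|_\infty$. Taking $u=U_se_p$, we obtain for every $p$
$$\|U_s^*[H,\Omega]U_se_p\|_2\le Ck^{-2}\|\psi\|_2 .$$

The operator $[\Omega,\Pi_0]$ only involves the frequencies with $||p|-k|\le2\ell$, and there are at most $Ck\ell$ of them. By \eqref{eq:entries}, its Hilbert--Schmidt norm is at most $C(k\ell)^{1/2}k\ell^{-1}\|\psi\|_2$. The Cauchy--Schwarz inequality in \eqref{eq:derivatives} gives
$$|F''(s)|\le C(k\ell)^{1/2}k^{-2}\|\psi\|_2\cdot(k\ell)^{1/2}k\ell^{-1}\|\psi\|_2=C\|\psi\|_2^2,$$
which is \eqref{eq:second}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
The least value of $|q|^2$ for $q\ne0$ tends to $8\pi^2/\sqrt3$. We use Claim \ref{cl:low} for $|q|\le Q$, and Claim \ref{cl:high} on dyadic annuli for $|q|>Q$. This gives
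$$\sum_{0<|q|\le5k/2}\frac{|\hat\rho(q)|^2}{|q|^2}\le\Big(\frac{3\sqrt3}{0.98\cdot2\pi}+o(1)+\frac C{Q^2}\Big)\Phi(\rho),$$
with $C$ independent of $Q$. The first term in the bracket is less than $0.85$. Fixing $Q$ large, we deduce from \eqref{eq:gainloss} that for large $m$
$$S_m(X,\mu)-S_m(X,dx)\ge\tfrac1{10}\Phi(\rho)\ge0 .$$

Assume that $S_m(X,\mu)=S_m(X,dx)$. Then $\Phi(\rho)=0$, so $\hat\rho(q)=0$ for $0<|q|\le5k/2$. The span of $(e_p)_{p\in B\setminus\{0\}}$ then realizes the maximum in Ky Fan's principle, and is therefore invariant under $\mathbf A$. For $p\in B\setminus\{0\}$ and $|q|>5k/2$, we have $p+q\notin B$, so
$$0=\langle\mathbf Ae_p,e_{p+q}\rangle=\frac{\hat\rho(q)}{|p||p+q|}.$$
Hence $\rho=1$.
\end{proof}

\subsection{The optimal lattice and proof of Theorem \ref{theo:torus}}
By Proposition \ref{prop:flat}, for large $m$ the number $\sigma_m$ is the infimum of $S_m$ over the flat tori in a compact neighborhood of $g_{eq}$. It is therefore attained. All minimizers are flat, and they converge to $g_{eq}$.

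Let $\Gamma^*\subset\mathbb C$ be the dual lattice of $g_{eq}$. We parametrize flat tori of unit area by $z$ in the unit disk, the dual lattice being the image of $\Gamma^*$ under
$$p\mapsto p_z=\frac{p-z\bar p}{\sqrt{1-|z|^2}} .$$
We write $S_m(z)$ and $R(z)$ for the corresponding values. The minimizers have parameters $z_m\to0$. If $p=|p|e^{i\theta}$, then
\begin{equation}\label{eq:poisson}
\frac1{|p_z|^2}=\frac1{|p|^2}\cdot\frac{1-|z|^2}{|1-ze^{-2i\theta}|^2}=\frac1{|p|^2}\Big(1+2\operatorname{Re}\sum_{j\ge1}z^je^{-2ij\theta}\Big).
\end{equation}

\medskip
\noindent\textbf{Step 1: $z_m=O(m^{-5/8})$.}
Let $N(\Lambda)$ be the number of lattice points with $|p_z|^2\le\Lambda$. The Poisson formula gives, uniformly for $z$ near $0$,
$$\int_0^\Lambda N(s)\,ds=\frac{\Lambda^2}{8\pi}+\sum_{x\ne0}\frac{\Lambda\,J_2(\sqrt\Lambda|x|)}{\pi|x|^2}=\frac{\Lambda^2}{8\pi}+O(\Lambda^{3/4}),$$
where $x$ ranges over the period lattice and $J_2$ is the Bessel function. Integrating by parts, we find
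$$\Psi(\Lambda):=\sum_{p\ne0}\Big(\frac1{|p_z|^2}-\frac1\Lambda\Big)_+=\int_0^\Lambda\frac{N(s)-1}{s^2}\,ds=\frac{\log\Lambda}{4\pi}+\frac1\Lambda+c(z)+O(\Lambda^{-5/4})$$
for some function $c(z)$. We have $S_m(z)=\min_\Lambda(\Psi(\Lambda)+m/\Lambda)$, and the minimum is attained at a value of $\Lambda$ comparable to $m$. Identifying the constant term with \eqref{eq:weyl}, we obtain
$$S_m(z)=\frac1{4\pi}\log(m+1)+c_0+R(z)+O(m^{-5/4}).$$
By \eqref{eq:kronecker}, the function $4\pi R(z)+\log(1-|z|^2)$ is harmonic. It is invariant under $z\mapsto e^{2\pi i/3}z$, so $4\pi(R(z)-R(0))=|z|^2+O(|z|^3)$. Since $S_m(z_m)\le S_m(0)$, we get $|z_m|^2\le Cm^{-5/4}$.

\medskip
\noindent\textbf{Step 2: the case $\bar\lambda_m(g_{eq})=\bar\lambda_{m+1}(g_{eq})$.}
Let $k^2$ be this eigenvalue, and let $n$ be the number of points of $\Gamma^*$ on the circle $|p|=k$. Then $m=\#\{0<|p|<k\}+j$ with $1\le j\le n-1$.

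By \eqref{eq:poisson}, the sum of $|p_z|^{-2}$ over an orbit of the rotation of order six is $6|p|^{-2}(1+O(|z|^3))$. On such an orbit, the linear term $2\operatorname{Re}(ze^{-2i\theta})$ takes a value at least $|z|$ and a value at most $-|z|$. Let $\bar x$ be the mean of the $n$ numbers $|p_z|^{-2}$ with $|p|=k$. For small $z$, the largest of them is at least $\bar x+|z|/(2k^2)$, and the smallest is at most $\bar x-|z|/(2k^2)$.

The sum of the $j$ largest of these numbers, minus $j\bar x$, is a concave function of $j$. It is at least $|z|/(2k^2)$ for $j=1$ and for $j=n-1$, hence for every $j$ in between. Therefore
$$S_m(z)\ge S_m(0)\big(1-C|z|^3\big)+\frac{|z|}{2k^2}\ge S_m(0)+|z|\Big(\frac cm-C|z|^2\log m\Big).$$
By Step 1, the last bracket is positive at $z=z_m$ for large $m$. Hence $z_m=0$, which proves (1).

\medskip
\noindent\textbf{Step 3: the case $\bar\lambda_m(g_{eq})<\bar\lambda_{m+1}(g_{eq})$.}
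For $z$ near $0$, the $m$ shortest nonzero vectors come from a fixed subset of $\Gamma^*$. By \eqref{eq:poisson}, $S_m(z)$ then coincides with a finite positive combination of Poisson kernels. This is a nonconstant harmonic function on the unit disk, so it has no local minimum. Thus $g_{eq}$ is not a minimizer, and this holds for every such $m$. Together with Step 1, this proves (2). \qed

\end{document}
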